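\documentclass[a4paper,10pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}
\numberwithin{equation}{section}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\calo}{\mathcal O}
\newcommand{\calc}{\mathcal C}
\newcommand{\cale}{\mathcal E}
\newcommand{\calv}{\mathcal V}
\newcommand{\gota}{\mathfrak a}
\newcommand{\gotp}{\mathfrak p}
\newcommand{\gotq}{\mathfrak q}
\newcommand{\da}{\widehat D}
\newcommand{\dsas}{\mathrm d_{\rm as}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Prob}{Prob}

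\begin{document}

\title[Power-free values in polynomially many variables]{Power-free values in polynomially many variables: density and Haar measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be the ring of $S$-integers in a number field and let $f\in D[x_1,\dots,x_n]$ have degree $d$. The points where $f$ is $k$-free are conjectured to have a density given by an Euler product, which is then the Haar measure of their profinite closure. Unconditional results for general $f$ have required either that $k$ be proportional to $d$, or that the Birch rank of $f$ be exponential in $d$.

For large $d$, we prove the conjecture for all $k\ge d^{\varepsilon}$ when the rank is at least $d^{2/\varepsilon}$. We prove it for square-free values when the rank is at least $d^{7\log d}$.

No exponential sums are used. We show that a counterexample would have too few distinct restrictions to linear subspaces.
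\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
A set defined by one congruence condition at each prime comes with a natural guess for its density, namely the product of the local proportions. Power-free values of polynomials are a classical test of this guess, and in most cases it has not been verified.

Let $D$ be the ring of $S$-integers in a number field $K$. Let $\da=\prod_\gotp\da_\gotp$ be its profinite completion and $\mu=\prod_\gotp\mu_\gotp$ the Haar probability measure on $\da^n$. Given a square-free polynomial $f\in D[x_1,\dots,x_n]$ of degree $d$ and an integer $k\ge2$, put
$$U_\gotp:=\{x\in\da_\gotp^n\mid f(x)\notin\gotp^k\da_\gotp\}\qquad\text{and}\qquad X_{f,k}:=D^n\cap\prod_\gotp U_\gotp\,.$$
Thus $X_{f,k}$ is the set of points at which $f$ is $k$-free. The conjecture is that its asymptotic density exists and satisfies
\begin{equation}\label{e:conj}
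\dsas(X_{f,k})=\prod_\gotp\mu_\gotp(U_\gotp)\,.
\end{equation}

Demangos and Longhi \cite{DL} investigate when the density of a subset of $D^n$ equals the measure of its closure in $\da^n$. They observe in \cite[\S6.3]{DL} that, if the product is not zero, \eqref{e:conj} forces the closure of $X_{f,k}$ to be all of $\prod U_\gotp$. In their terminology, $X_{f,k}$ is then \emph{openly Eulerian}. This weak form of the conjecture is open as well, and it is the model for their question (Q1) on inverse images of openly Eulerian sets.

The whole difficulty lies in the condition of Poonen and Stoll \cite{PS}:
\begin{equation}\label{e:tail}
\lim_{M\to\infty}\dsas^+\big(\{x\in D^n\mid \gotp^k\text{ divides }f(x)\text{ for some }\gotp\text{ with }\|\gotp\|>M\}\big)=0\,,
\end{equation}
where $\dsas^+$ is the upper density. The analogous condition for subvarieties of codimension $2$ is Ekedahl's sieve \cite{Ek}. Over $\Z$, versions of \eqref{e:conj} follow from the $abc$ conjecture \cite{Gra,Po}, and \cite{Po} also treats function fields unconditionally. Special polynomials such as discriminants can be handled by invariant theory \cite{Bh,BSW}. For polynomials of no special shape over $\Z$, there are two kinds of unconditional results.
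\begin{itemize}
\item \emph{Large $k$.} The conjecture holds for $k\ge(3d+1)/4$, by \cite{Br} in one variable and by Lapkova and Xiao \cite{LX} in general. Smaller multiples of $d$ suffice in two variables (see \cite{Gre,Br}). Square-free values of quartics in one variable were recently settled in \cite{OA}.
\item \emph{Large rank.} Let $f_d$ be the homogeneous part of degree $d$ of $f$. The \emph{Birch rank} $\rk f$ is the codimension in affine $n$-space of the locus $\nabla f_d=0$; so $\rk f=n$ when $f_d$ is non-singular. Destagnol and Sofos \cite{DS} proved \eqref{e:conj} for $k=2$ when $\rk f>\max\{1,\frac13(d-1)2^d\}$.
\end{itemize}
The factor $2^d$ comes from Weyl differencing in Birch's method \cite{Bi}. It has recently been removed over function fields \cite{HL}, while over $\Z$ it is still present in the latest refinement of Birch's theorem \cite{DW}.

\subsection{Our results}
We prove the conjecture in a range where $k$ is a small power of $d$ and the rank is polynomial in $d$.

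\begin{thm}\label{t:main}
Let $D$ be the ring of $S$-integers in a number field, let $f\in D[x_1,\dots,x_n]$ have degree $d$, and let $k\ge2$. Then \eqref{e:conj} holds in each of the following cases:
\begin{itemize}
\item[{\bf (a)}] $k\ge d^{\varepsilon}$ and $\rk f\ge d^{2/\varepsilon}$, where $0<\varepsilon\le1$ and $d\ge d_0(\varepsilon)$;
\item[{\bf (b)}] $k\ge3d^{2/(j+1)}$ and $\rk f\ge\binom{d+j-1}{j}$, where $j\ge2$ is an integer and $d\ge d_0(j)$;
\item[{\bf (c)}] $\rk f\ge d^{7\log d}$ and $d\ge d_0$, with no further condition on $k$.
\end{itemize}
The thresholds $d_0$ are independent of $D$ and $f$. If no $U_\gotp$ is empty, then $X_{f,k}$ is openly Eulerian and its density is the Haar measure of its closure $\prod U_\gotp$.
\end{thm}

For instance, in large degree, non-singular forms in $d(d+1)/2$ variables satisfy the conjecture for all $k\ge3d^{2/3}$. All three cases come from one criterion, Theorem \ref{t:crit}, which can be checked numerically for any $d$ and $k$.

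\begin{eg}\label{eg:1000}
If $d=1000$ and $\rk f\ge500\,000$, then \eqref{e:conj} holds for all $k\ge200$. The results for arbitrary $n$ quoted above need $k\ge751$ or $\rk f>10^{303}$.
\end{eg}

\subsubsection{The method}
Take $D=\Z$ and suppose that $f(x)$ is divisible by the $k$-th power of a large prime for a positive proportion of the points $x$ of size $H$. We count the restrictions of $f$ to linear subspaces, in three steps.

First, restrict $f$ to a line of fixed direction. The result lies in a box containing about $H^{d^2/2}$ polynomials in one variable. If the line contains many bad points, we show that the restriction is confined to a family of only $H^E$ polynomials, where $E\le d(d+1)/k$.

Secondly, any such family behaves as if its members had degree about $r=\sqrt{2E}$. More precisely, a typical member is almost determined by its values at $r$ random integers of size $H$.

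Thirdly, we interpolate along many lines inside a subspace of dimension $j$. This leaves $H^{O(r^{j+1})}$ possibilities for the restriction of $f$ to that subspace. A polynomial of large rank, however, has about $H^{d^j/j!}$ different restrictions. For suitable $j$ these two counts are incompatible.

\subsubsection{Earlier ideas used here}
Lattices have served in this subject since Greaves \cite{Gre}, and they are used to count polynomials with prescribed square divisors in \cite{BS}. Our control of successive minima through the ring structure is of the kind found in \cite{BST,FHM,Ve}. The second step rests on the principle behind Gallagher's larger sieve \cite{Ga}. The interpolation points in the third step are those of Chung and Yao \cite{CY}. The lower bound for the number of restrictions is a variant of theorems of Harris, Mazur and Pandharipande \cite{HMP} and of Starr \cite{St}.

\begin{rmks}\begin{itemize}\item[]
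\item[{\bf 1.}] We do not prove the full conjecture. The method needs many variables and gives nothing new for square-free values in small degree. For $k=2$ it falls short of a polynomial bound on the rank.
\item[{\bf 2.}] Unlike \cite{DS}, we obtain no error term.
\end{itemize}\end{rmks}

\subsection{Structure of this paper}
Section \ref{s:prelim} fixes the notation and proves two preliminary lemmas. The three steps above occupy Sections \ref{s:pack}, \ref{s:sieve} and \ref{s:flat}; the last two of these make no reference to power-free values. In Section \ref{s:dens} we deduce Theorem \ref{t:main} and raise some questions.

\section{Notations and some prerequisites}\label{s:prelim}

\subsection{Basic notations and conventions}
Let $\calo$ be the ring of integers of $K$ and $\nu=[K:\Q]$. We work over $\calo$ until \S\ref{ss:sint}. The index of an ideal $\gota$ is $\|\gota\|$. For $a\in K$ we let $|a|$ be the largest modulus of a conjugate of $a$, and for vectors we take the maximum over the coordinates. The letter $H$ denotes a large parameter, and
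$$\calo(H):=\{a\in\calo\mid |a|\le H\}\,,\qquad N:=H^\nu\,,$$
so that $\#\calo(H)\asymp N$.

The degree $d\ge2$ is fixed. A polynomial of degree at most $d$ over $\calo$ is \emph{$H$-bounded} if its coefficients $a$ in degree $i$ satisfy $|a|\ll H^{d-i}$. Implied constants may depend on all fixed data, including the constants implied in hypotheses. They never depend on $H$, nor on objects that vary with $H$. The same uniformity is understood in the notation $o(\cdot)$.

We use the following standard estimates, in which $\calo(H)$ can be replaced by $\calo(CH)$ for any fixed $C$.
\begin{itemize}
\item[(C1)] A non-zero polynomial of bounded degree in $s$ variables has $O(N^{s-1})$ zeros in $\calo(H)^s$.
\item[(C2)] There are $O(T)$ ideals of index at most $T$. If $\|\gota\|\le N$, each class modulo $\gota$ contains $O(N/\|\gota\|)$ elements of $\calo(H)$.
\item[(C3)] If $0\ne b\in\calo$ and $|b|\ll H^d$, then $b$ has $O(N^\eta)$ divisors in $\calo(H)$, for every $\eta>0$.
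\end{itemize}
For (C3), combine the divisor bound for ideals with the fact that a principal ideal has $O((\log H)^\nu)$ generators in $\calo(H)$.

Two numerical quantities will recur. We put
\begin{equation}\label{e:E}
E(d,k):=\min_{0\le u<d}\left(\frac{d(d-u+1)}{k}+\frac{u(u+1)}2\right),
\end{equation}
where $u$ runs over integers. For real $E>0$, we let $r(E)$ be the least positive integer $r$ with $r(r+1)/2\ge E$. We say that $E$ is \emph{admissible} for a form $G$ of degree $d$ if there is an integer $j\ge2$ such that
\begin{equation}\label{e:adm}
E\cdot\binom{r(E)+j-2}{j-1}<\min\left\{\rk G\,,\ \binom{d+j-1}{j}\right\}.
\end{equation}
Any positive number smaller than an admissible one is admissible.

\subsection{Configurations in dense sets}
We need the theorem of Furstenberg and Katznelson \cite{FK} in the following form. Given $s$ and $\alpha'>0$, there is an $L$ such that every subset of $\{1,\dots,L\}^s$ of density at least $\alpha'$ contains points $a,\ a+h\mathbf e_1,\dots,a+h\mathbf e_s$ with $1\le h\le L$. Here the $\mathbf e_i$ are the standard basis vectors. Averaging as in Varnavides \cite{Va} gives many configurations.

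\begin{lem}\label{l:var}
Fix $\Z$-linear maps $\varphi_1,\dots,\varphi_s\colon\calo^{m+1}\to\calo^n$ and $\alpha>0$. Let $H$ be large and let $A\subseteq\calo(H)^n$ satisfy $\#A\ge\alpha N^n$. Then there are $\gg N^{n+m+1}$ pairs $(x,c)\in A\times\calo(H)^{m+1}$ such that $x+\varphi_i(c)\in A$ for all $i$.
\end{lem}

\begin{proof}
Choose $\alpha'>0$, depending only on $\alpha$, $n$ and $K$, with $\#A\ge2\alpha'\,\#\calo(2H)^n$. Let $L$ be as above. Fix $0<\delta\le1/L$ so small that $|\sum a_i\varphi_i(c)|\le H$ for all $a\in\{1,\dots,L\}^s$ and $c\in\calo(\delta H)^{m+1}$.

To each pair $(x,c)\in\calo(2H)^n\times\calo(\delta H)^{m+1}$ attach the set of those $a\in\{1,\dots,L\}^s$ with $x+\sum a_i\varphi_i(c)\in A$. These sets have average density at least $2\alpha'$. So a proportion at least $\alpha'$ of them have density at least $\alpha'$, and each of those yields some $a$ and $h$. The pair $\big(x+\sum a_i\varphi_i(c),\,hc\big)$ then has the required property. It determines $(x,c)$ once $a$ and $h$ are given, so each pair arises at most $L^{s+1}$ times.
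\end{proof}

\subsection{Restrictions to linear subspaces}
The next lemma is the only geometric input.

\begin{lem}\label{l:rank}
Let $G\in\calo[x_1,\dots,x_n]$ be a form of degree $d$, let $j\ge1$, and put $\rho:=\min\{\rk G,\binom{d+j-1}{j}\}$. There is a linear map $Y\colon\Z^j\to\Z^n$, with $G\circ Y\ne0$, having the following property. Let $F\in\calo[x_1,\dots,x_n]$ have leading form $G$, and put
$$\Phi_x(z):=F(x+Yz)\in\calo[z_1,\dots,z_j]\,.$$
After $O(N^{n-1})$ points are removed from $\calo(H)^n$, every fibre of the map $x\mapsto\Phi_x$ has $O(N^{n-\rho})$ elements.
\end{lem}

\begin{proof}
Embed $K$ in $\C$. Let $V$ be the space of complex forms of degree $d-1$ in $z_0,\dots,z_j$, which has dimension $\binom{d+j-1}{j}$. For $y=(y_0,\dots,y_j)\in(\C^n)^{j+1}$, let $V(y)\subseteq V$ be spanned by the $n$ forms $(\partial_iG)(z_0y_0+\dots+z_jy_j)$. We claim that the generic dimension $\rho'$ of $V(y)$ is at least $\rho$.

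We may assume $\rho'<\dim V$. Consider the variety $Z$ of pairs $(\xi,y)$, where $\xi$ is a non-zero linear functional on $V$ vanishing on $V(y)$. Projecting to $y$ gives
$$\dim Z\ge(j+1)n+\dim V-\rho'.$$
Now fix $\xi\ne0$. The fibre $Z_\xi$ is defined by homogeneous equations in $y$, so all its components contain $0$. Powers of linear forms span $V$, so there is a $\gamma\in\C^{j+1}$ with $\xi\big((\sum\gamma_az_a)^{d-1}\big)\ne0$. On the $n$-dimensional subspace $\{(\gamma_0x,\dots,\gamma_jx)\mid x\in\C^n\}$, the equations of $Z_\xi$ reduce to $\nabla G(x)=0$. By the affine dimension theorem, $Z_\xi$ has codimension at least $\rk G$. Hence
$$\dim Z\le\dim V+(j+1)n-\rk G\,,$$
and so $\rho'\ge\rk G$. This proves the claim.

By Zariski density we can choose $y\in(\Z^n)^{j+1}$ such that $\dim V(y)\ge\rho$ and the map $Yz:=z_1y_1+\dots+z_jy_j$ satisfies $G\circ Y\ne0$. The columns of the Jacobian matrix of $x\mapsto\Phi_x$ are the coefficient vectors of the polynomials $(\partial_iF)(x+Yz)$. For $F=G$, some $\rho\times\rho$ minor is non-zero at $x=y_0$.

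In the row of a monomial of degree $h$ in $z$, the entries have degree at most $d-1-h$ in $x$. Their parts of that degree depend only on $G$. Therefore the same minor is a non-zero polynomial in $x$ for every $F$. Remove its zeros, using (C1). Then fix $\Phi_x$ and the $n-\rho$ variables that do not index columns of the minor. The other variables form a non-singular solution of $\rho$ equations of degree at most $d$, and B\'ezout's theorem allows at most $d^\rho$ such solutions.
\end{proof}

\section{Polynomials with many large power divisors}\label{s:pack}

In this section the polynomials are in one variable $t$, and $k\ge2$. We shall describe a polynomial by listing some primes whose $k$-th powers divide its values. Specifying such a prime $\gotp$ costs a factor $\|\gotp\|$, whereas it imposes a congruence of index $\|\gotp\|^k$. The next lemma limits how skew the resulting lattice can be.

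\begin{lem}\label{l:latt}
Let $P\in\calo[t]$ be $H$-bounded, of degree $d$ and irreducible over $K$. Let $\gotp_1,\dots,\gotp_s$ be distinct primes, with product $\gotq$, and let $t_1,\dots,t_s\in\calo$ satisfy $P(t_i)\in\gotp_i^k$. Assume $\|\gotq\|^k\ge N^{d(d-u)}$ for an integer $0\le u<d$. Then the lattice
$$\Lambda:=\{Q\in\calo[t]\mid\deg Q<d\text{ and }Q(t_i)\in\gotp_i^k\text{ for all }i\}$$
contains $O(N^{u(u+1)/2})$ polynomials which are $H$-bounded.
\end{lem}

\begin{proof}
For $Q=\sum Q_it^i$ put $|Q|_H:=\max|Q_i|H^i$. We must count the $Q\in\Lambda$ with $|Q|_H\ll H^d$. For $1\le i\le d$, let $\lambda_i$ be the least $\lambda$ such that the $Q\in\Lambda$ with $|Q|_H^\nu\le\lambda$ span a $K$-space of dimension at least $i$.

The lattice $\Lambda$ is an $\calo$-module. Multiplying by an integral basis of $\calo$, we see that its $\nu d$ successive minima over $\Z$ are, up to constants, the numbers $\lambda_i^{1/\nu}$, each repeated $\nu$ times. By the Chinese Remainder Theorem, $\Lambda$ has index $\|\gotq\|^k$ in the lattice of all polynomials of degree less than $d$. So Minkowski's second theorem gives
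\begin{equation}\label{e:mink}
\lambda_1\cdots\lambda_d\asymp\|\gotq\|^kN^{d(d-1)/2}.
\end{equation}
Let $h$ be the number of indices $i$ with $\lambda_i\le N^d$. By the usual bound for lattice points in terms of successive minima \cite{He}, the number we want is
\begin{equation}\label{e:count}
\ll\prod_{i\le h}\frac{N^d}{\lambda_i}\,.
\end{equation}

Let $a$ be the leading coefficient of $P$ and put $\Theta Q:=atQ-Q_{d-1}P$. Then $\Theta$ maps $\Lambda$ into itself. Since $|P|_H\ll H^d$, we have $|\Theta Q|_H\ll H|Q|_H$. Moreover, $\Theta$ is multiplication by $at$ in the field $K[t]/(P)$. A $\Theta$-stable $K$-subspace is an ideal of this field, so it is zero or everything. Applying this to the subspace that defines $\lambda_i$, we get
\begin{equation}\label{e:gap}
\lambda_{i+1}\ll N\lambda_i\qquad(1\le i<d).
\end{equation}

Suppose first that $h\le u$. Then $\lambda_{h+1}>N^d$, and \eqref{e:gap} gives $N^d/\lambda_i\ll N^{h+1-i}$ for $i\le h$. So \eqref{e:count} is $O(N^{h(h+1)/2})$, which is enough.

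Suppose now that $h>u$. Then \eqref{e:gap} gives $\lambda_{h+l}\ll N^{d+l}$ for $1\le l\le d-h$. By \eqref{e:mink}, the product in \eqref{e:count} is
$$\ll\frac{N^{dh}\,\lambda_{h+1}\cdots\lambda_d}{\|\gotq\|^kN^{d(d-1)/2}}\ll N^{\frac{d(d+1)}2+\frac{(d-h)(d-h+1)}2-d(d-u)}.$$
The exponent is largest for $h=u+1$, where it equals $u(u+1)/2$.
\end{proof}

\begin{prop}\label{p:pack}
Fix an integer $L\ge1$ and a non-zero $a\in\calo$. Let $\calc(a,L)$ be the set of $H$-bounded polynomials $P\in\calo[t]$ of degree $d$, with leading coefficient $a$, such that:
\begin{enumerate}
\item $P$ is irreducible over $K$;
\item for at least $d^3$ integers $0\le t<L$, there is a prime $\gotp$ with $\|\gotp\|>N^{1/2}$ and $P(t)\in\gotp^k$.
\end{enumerate}
Then $\#\calc(a,L)\ll N^{E(d,k)}$.
\end{prop}

\begin{proof}
Let $u$ attain the minimum in \eqref{e:E}, and take $P\in\calc(a,L)$. For large $H$, a prime with $\|\gotp\|>N^{1/2}$ does not divide $a$, and the integers $0,\dots,L-1$ are distinct modulo $\gotp$. So it divides at most $d$ of the values $P(0),\dots,P(L-1)$. Hence condition (2) provides $d^2$ distinct primes $\gotp_i$ of index greater than $N^{1/2}$, and integers $0\le t_i<L$, with $P(t_i)\in\gotp_i^k$.

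The $k$-th power of the product of these primes has index greater than $N^{d^2}$. So there is a least $s\le d^2$ such that $\gotq=\gotp_1\cdots\gotp_s$ satisfies $\|\gotq\|^k\ge N^{d(d-u)}$. Since $P(t_s)\ne0$ and $|P(t_s)|\ll H^d$, we have $\|\gotp_s\|^k\ll N^d$. Therefore
$$\|\gotq\|^k\ll N^{d(d-u+1)}.$$
By (C2), there are $O(N^{d(d-u+1)/k})$ possibilities for the list $(\gotp_i,t_i)_{i\le s}$.

If $P'\in\calc(a,L)$ has the same list as $P$, then $P'-P$ is an $H$-bounded element of the lattice in Lemma \ref{l:latt}. So each list belongs to $O(N^{u(u+1)/2})$ polynomials.
\end{proof}

\section{A larger sieve for families of polynomials}\label{s:sieve}

An integral polynomial satisfies $P(t)\equiv P(t')$ modulo $t-t'$. Thus every known value reveals a residue of any other value, to a modulus of index about $N$. If $r$ random values leave $P$ undetermined, then the first must have carried as much information as $r$ such residues, the second as much as $r-1$, and so on. This requires a family with more than $N^{r(r+1)/2}$ members. We now make this precise.

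Let $\theta$ be a probability measure on a finite set $\calc\subset\calo[t]$. For $P\in\calc$ and $t_1,\dots,t_i\in\calo$, put
$$[P]_{t_1,\dots,t_i}:=\{P'\in\calc\mid P'(t_l)=P(t_l)\text{ for all }l\le i\}\,.$$
We say that $P$ is \emph{$\varepsilon$-likely at $t_1,\dots,t_r$} if $\theta(P)>0$ and $\theta(P)\ge N^{-\varepsilon}\,\theta([P]_{t_1,\dots,t_r})$. The point of this definition is that
\begin{equation}\label{e:list}
\text{at most $N^\varepsilon$ polynomials which are $\varepsilon$-likely at $t_1,\dots,t_r$ take given values there.}
\end{equation}

\begin{prop}\label{p:sieve}
Fix $E>0$, $0<\varepsilon\le\frac12$ and $C\ge1$, and put $r=r(E)$. Let $\calc$ be a set of $O(N^E)$ polynomials which are $H$-bounded, and let $\theta$ be any probability measure on $\calc$. Choose $P$ according to $\theta$ and $t_1,\dots,t_r$ uniformly in $\calo(CH)$, all independently. Then $P$ is $\varepsilon$-likely at $t_1,\dots,t_r$ with probability $1-o(1)$.
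\end{prop}

\begin{proof}
Let $\cale$ be the event that $P$ is not $\varepsilon$-likely. Fix $\eta>0$ with $6r\eta<\varepsilon$. We say that a statement holds \emph{almost always} if it fails with probability $O(N^{-\eta})$.

Let $t$ be one more independent uniform element of $\calo(CH)$. For $0\le i\le r$ put
$$q_i(t):=\frac{\theta([P]_{t_1,\dots,t_i,t})}{\theta([P]_{t_1,\dots,t_i})}\,,$$
where the denominator is $1$ for $i=0$. The product telescopes, so that
\begin{equation}\label{e:chain}
\theta(P)\le\theta([P]_{t_1,\dots,t_r})=\prod_{i=0}^{r-1}q_i(t_{i+1})\,.
\end{equation}

\smallskip\noindent\emph{Step 1: almost always, $\cale$ implies $q_r(t)\le2N^{-\varepsilon}$.}

Fix $P,t_1,\dots,t_r$ for which $\cale$ holds. The polynomial $P$ itself contributes less than $N^{-\varepsilon}$ to $q_r(t)$. Any other $P'$ agrees with $P$ at no more than $d$ points. So the remaining contribution has mean $O(1/N)$ over $t$. By Markov's inequality, it is almost always at most $N^{-1+\eta}\le N^{-\varepsilon}$.

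\smallskip\noindent\emph{Step 2: almost always, for $1\le i\le r$,}
\begin{equation}\label{e:step}
q_i(t)\ge N^{-\eta}\,\frac{q_{i-1}(t)}{q_{i-1}(t)+N^{-1+2\eta}}\,.
\end{equation}

Condition on $t_1,\dots,t_{i-1}$, on the class $[P]_{t_1,\dots,t_{i-1}}$, and on $t$. Let $\pi$ be the conditional law of $P$. It does not depend on $t_i$. Put $v=P(t)$ and $w=P(t_i)$, and let $\bar v$ be the class of $v$ modulo $t-t_i$. For fixed $t_i$, the class $\bar v$ is determined both by $v$ and by $w$. With the usual notation for marginal and conditional probabilities,
$$q_{i-1}(t)=\pi(v)\,,\qquad q_i(t)=\pi(v\mid w)\,,\qquad\pi(v\mid\bar v)=\frac{\pi(v)}{\pi(\bar v)}\,.$$
For fixed $t_i$, the pairs $(v,w)$ with $\pi(v\mid w)<N^{-\eta}\pi(v\mid\bar v)$ have total probability at most
$$N^{-\eta}\sum_w\pi(w)\sum_v\pi(v\mid\bar w)=N^{-\eta},$$
where $\bar w$ is the class of $w$. So almost always $q_i(t)\ge N^{-\eta}\pi(v)/\pi(\bar v)$.

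Next fix $v$ and let $t_i$ vary. By (C3), the mean of $\pi(\bar v)-\pi(v)$ is
$$\sum_{v'\ne v}\pi(v')\,\Prob\big(t-t_i\text{ divides }v-v'\big)\ll N^{-1+\eta}.$$
Hence almost always $\pi(\bar v)\le\pi(v)+N^{-1+2\eta}$. The two estimates together give \eqref{e:step}.

\smallskip\noindent\emph{Step 3: conclusion.}

Suppose that \eqref{e:step} holds and $q_i(t)\le\frac12N^{-\eta}$. Then $q_{i-1}(t)\le N^{-1+2\eta}$, and using \eqref{e:step} again we find $q_{i-1}(t)\le2N^{-1+3\eta}q_i(t)$. Start from Step 1 and descend on $i$. Since $3r\eta<\varepsilon/2$, for large $N$ we obtain that almost always $\cale$ implies
$$q_i(t)\le\delta_i:=N^{-(r-i)-\varepsilon/2}\qquad(0\le i\le r).$$

It remains to replace $t$ by $t_{i+1}$, for $i<r$. Let $p_i$ be the conditional probability, given $P,t_1,\dots,t_i$, that $q_i(t)>\delta_i$. As $t$ is independent of $(P,t_1,\dots,t_r)$, we have just shown that the mean of $\mathbf 1_\cale\,p_i$ is $O(N^{-\eta})$. Thus
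$$\Prob\big(\cale\text{ and }p_i>N^{-\eta/2}\big)\ll N^{-\eta/2}.$$
Given $P,t_1,\dots,t_i$, the point $t_{i+1}$ has the same law as $t$. Therefore
$$\Prob\big(p_i\le N^{-\eta/2}\text{ and }q_i(t_{i+1})>\delta_i\big)\le N^{-\eta/2}.$$
So, outside an event of probability $O(N^{-\eta/2})$, the event $\cale$ implies $q_i(t_{i+1})\le\delta_i$ for all $i<r$. By \eqref{e:chain}, it then implies
$$\theta(P)\le N^{-r(r+1)/2-r\varepsilon/2}\le N^{-E-\varepsilon/2}.$$
Since $\#\calc\ll N^E$, the polynomials satisfying this inequality have total measure $O(N^{-\varepsilon/2})$.
\end{proof}

\section{From lines to linear subspaces}\label{s:flat}

We now show that the restrictions of a polynomial of large rank to lines cannot often lie in a small family.

\begin{thm}\label{t:flat}
Let $G\in\calo[x_1,\dots,x_n]$ be a form of degree $d$, and let $E$ be admissible for $G$. There is a finite set $\calv\subset\Z^n$, with $G(e)\ne0$ for all $e\in\calv$, having the following property. Let $F$ be an $H$-bounded polynomial with leading form $G$, and let $\calc\subset\calo[t]$ have $O(N^E)$ elements. Then
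$$\#\{x\in\calo(H)^n\mid F(x+te)\in\calc\text{ for all }e\in\calv\}=o(N^n)\,.$$
\end{thm}

Let $j$ be as in \eqref{e:adm}, put $r=r(E)$ and $m=d+j$, and take $\rho$, $Y$ and $\Phi_x$ from Lemma \ref{l:rank}. We first describe the lines that will be used.

\subsection{An arrangement of hyperplanes}
Throughout, $J$ denotes a subset of $\{1,\dots,m\}$ with $j-1$ elements. Choose linear forms $\ell_0,\dots,\ell_m\in\Z[z_1,\dots,z_j]$, any $j$ of which are linearly independent. For each $J$, let $b_J\in\Z^j$ be a non-zero common zero of the forms $\ell_i$ with $i\in J$. Put
$$e_J:=Yb_J\,,\qquad\calv:=\{e_J\}_J\,.$$
Since $G\circ Y\ne0$, a generic choice of the $\ell_i$ ensures $G(e_J)\ne0$ for all $J$.

For $c=(c_0,\dots,c_m)\in\calo^{m+1}$, consider the hyperplanes $\ell_i(z)=\Delta c_i$, where $\Delta$ is a positive integer specified below. If $I\subseteq\{0,\dots,m\}$ has $j$ elements, the hyperplanes indexed by $I$ meet in one point $z_I$. Those indexed by $J$ meet in a line, and for $i\notin J\cup\{0\}$ we have
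\begin{equation}\label{e:tJi}
z_{J\cup\{i\}}=z_{J\cup\{0\}}+t_{J,i}\,b_J\,,\qquad t_{J,i}:=\frac{\Delta c_i-\ell_i(z_{J\cup\{0\}})}{\ell_i(b_J)}\,.
\end{equation}
Each $z_I$ and each $t_{J,i}$ is linear in $c$, with rational coefficients. We fix $\Delta$ so that all these coefficients are integers.

Call $c$ \emph{general} if no $j+1$ of the hyperplanes have a common point. By (C1), all but $O(N^m)$ of the $c\in\calo(H)^{m+1}$ are general.

\begin{lem}[Chung--Yao]\label{l:cy}
If $c$ is general, a polynomial of degree at most $d$ in $z_1,\dots,z_j$ is determined by its values at the points $z_I$ with $I\subset\{1,\dots,m\}$.
\end{lem}

\begin{proof}
The product of the polynomials $\ell_i-\Delta c_i$ over $i\in\{1,\dots,m\}-I$ has degree $d$. It vanishes at all these points except $z_I$, and it does not vanish at $z_I$. So evaluation at the $\binom{d+j}{j}$ points is surjective. As the space of polynomials has dimension $\binom{d+j}{j}$, it is also injective.
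\end{proof}

Call $J$ \emph{initial} if $\max J\le r+j-2$. There are at most $\binom{r+j-2}{j-1}$ initial sets. If $J$ is not initial and $s=\max J$, then $\{1,\dots,s-1\}-J$ has $s-j+1\ge r$ elements. We fix a subset $I_J$ consisting of $r$ of them.

\subsection{Proof of Theorem \ref{t:flat}}
Let $A$ be the set to be counted. Assume that $\#A\ge\alpha N^n$ for some fixed $\alpha>0$ and arbitrarily large $H$. For $x\in\calo(H)^n$ the polynomials $F(x+te)$ are $H$-bounded, so we may suppose that all members of $\calc$ are $H$-bounded. Fix $0<\varepsilon\le\frac12$ so small that
\begin{equation}\label{e:eps}
E':=E\binom{r+j-2}{j-1}+\varepsilon\binom{m}{j-1}<\rho\,.
\end{equation}

Choose $(x,c)$ uniformly in $\calo(H)^n\times\calo(H)^{m+1}$ and put
$$P_J(t):=\Phi_x(z_{J\cup\{0\}}+tb_J)=F(x+Yz_{J\cup\{0\}}+te_J)\,.$$
Apply Lemma \ref{l:var} to the maps $c\mapsto Yz_{J\cup\{0\}}$. It shows that, with probability $\gg1$, we have $P_J\in\calc$ for all $J$. Let $\theta_J$ be the law of $P_J$ conditioned on the event $P_J\in\calc$.

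Let $J$ be a set which is not initial. The polynomial $P_J$ depends only on $x$ and on the $c_i$ with $i\in J\cup\{0\}$. Once these are given, \eqref{e:tJi} shows that the $r$ points $t_{J,i}$, for $i\in I_J$, are independent. Each of them is uniform on a subset of $\calo(CH)$ with $\#\calo(H)$ elements, where $C$ is a constant. So, on the event $P_J\in\calc$, the joint law of $P_J$ and these points is at most a constant times the law considered in Proposition \ref{p:sieve}, with $\theta=\theta_J$. Hence the probability that $P_J$ lies in $\calc$ but is not $\varepsilon$-likely at $(t_{J,i})_{i\in I_J}$ is $o(1)$.

It follows that we can fix a general $c$ and a set $A'\subseteq\calo(H)^n$, with $\#A'\gg N^n$, such that for every $x\in A'$:
\begin{enumerate}
\item $P_J\in\calc$ for all $J$;
\item if $J$ is not initial, then $P_J$ is $\varepsilon$-likely at $(t_{J,i})_{i\in I_J}$ with respect to $\theta_J$.
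\end{enumerate}

We count the possible families $(P_J)_J$ as $x$ varies in $A'$, treating the sets $J$ in order of increasing maximum. For an initial $J$ there are $O(N^E)$ possibilities, by (1). Suppose that $J$ is not initial, and let $s=\max J$. For $i\in I_J$, the set $J':=(J-\{s\})\cup\{i\}$ has smaller maximum than $J$, and $J'\cup\{s\}=J\cup\{i\}$. Therefore
$$P_J(t_{J,i})=\Phi_x(z_{J\cup\{i\}})=P_{J'}(t_{J',s})$$
is already known. By (2) and \eqref{e:list}, at most $N^\varepsilon$ possibilities remain for $P_J$. In total there are $O(N^{E'})$ families.

The family $(P_J)_J$ gives the values of $\Phi_x$ at all the points in Lemma \ref{l:cy}, so it determines $\Phi_x$. Lemma \ref{l:rank} now yields
$$N^n\ll\#A'\ll N^{n-1}+N^{E'}N^{n-\rho}.$$
For large $H$ this contradicts \eqref{e:eps}. \qed

\section{Density and measure for power-free values}\label{s:dens}

\subsection{Large primes}
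Combining Sections \ref{s:pack} and \ref{s:flat} gives the essential estimate.

\begin{prop}\label{p:large}
Let $G\in\calo[x_1,\dots,x_n]$ be a form of degree $d$ for which $E(d,k)$ is admissible, and let $\calv$ be as in Theorem \ref{t:flat}. Let $F$ be an $H$-bounded polynomial with leading form $G$. Let $A$ be the set of those $x\in\calo(H)^n$ such that:
\begin{enumerate}
\item $F(x+te)$ is irreducible in $K[t]$ for all $e\in\calv$;
\item $F(x)\in\gotp^k$ for some prime $\gotp$ with $\|\gotp\|>N^{1/2}$.
\end{enumerate}
Then $\#A=o(N^n)$.
\end{prop}

\begin{proof}
Fix $L\ge1$. For $e\in\calv$, call $x\in A$ \emph{$e$-rich} if at least $d^3$ of the points $x+te$, with $t=0,\dots,L-1$, belong to $A$.

Partition $\calo^n$ into segments $\{x+te\mid t=0,\dots,L-1\}$. For $H\ge L$, only $O(N^n/L)$ of them meet $\calo(H)^n$, with a constant independent of $L$. Each segment contains fewer than $d^3$ points of $A$ which are not $e$-rich, since otherwise the first of them would be $e$-rich. So all but $O(N^n/L)$ points of $A$ are $e$-rich for every $e\in\calv$.

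For such a point $x$, all the polynomials $F(x+te)$ lie in $\calc:=\bigcup_{e\in\calv}\calc(G(e),L)$. By Proposition \ref{p:pack}, $\#\calc\ll N^{E(d,k)}$. So Theorem \ref{t:flat} shows that there are $o(N^n)$ such points. Thus $\limsup\#A/N^n\ll1/L$, and $L$ is arbitrary.
\end{proof}

\subsection{Passing to $S$-integers}\label{ss:sint}
We use the asymptotic density of \cite[\S4.3.2]{DL}. Fix a bounded set $B\subset\prod_{v\in S}K_v^n$ satisfying conditions (B1) and (B2) given there; for $D=\Z$ one can take $B=[-1,1]^n$. Then
$$\dsas(X):=\lim\frac{\#(X\cap\kappa B)}{\#(D^n\cap\kappa B)}\,,$$
where $\kappa\in K^*$ and $\min_{v\in S}|\kappa|_v\to\infty$, the absolute values being normalized. We need two properties from \cite[\S4.2--4.3]{DL}. First, $\#(D^n\cap\kappa B)\asymp\prod_{v\in S}|\kappa|_v^n$. Secondly, a set defined by finitely many congruences has density equal to the Haar measure of its closure.

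\begin{thm}\label{t:crit}
Let $f\in D[x_1,\dots,x_n]$ have degree $d\ge2$ and rank at least $3$, and let $k\ge2$. Put $E=E(d,k)$ and $r=r(E)$. Assume that
$$E\cdot\binom{r+j-2}{j-1}<\min\left\{\rk f\,,\ \binom{d+j-1}{j}\right\}$$
for some $j\ge2$. Then \eqref{e:conj} holds. If no $U_\gotp$ is empty, the density of $X_{f,k}$ is positive and its closure is $\prod U_\gotp$.
\end{thm}

\begin{proof}
After multiplying $f$ by an $S$-unit, we may assume that its coefficients lie in $\calo$. Put $G=f_d$ and take $\calv$ as in Proposition \ref{p:large}. A reducible form has rank at most $2$, so $G$ and $f$ are absolutely irreducible. We first prove \eqref{e:tail}.

\smallskip\noindent\emph{Rescaling.}
Let $\kappa$ satisfy $|\kappa|_v\ge1$ for all $v\in S$, and put $N_0=\prod_{v\in S}|\kappa|_v$. By the $S$-unit theorem, there is an $S$-unit $w$ such that $|w\kappa|_v\asymp1$ at the finite places of $S$ and every conjugate of $w\kappa$ has modulus $\asymp N_0^{1/\nu}$. Multiply $w$ by a fixed $S$-unit of large valuation at the finite places of $S$. We can then arrange that
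$$w\in\calo(H)\qquad\text{and}\qquad w\,(D^n\cap\kappa B)\subseteq\calo(H)^n,$$
where $H$ is a constant multiple of $N_0^{1/\nu}$. In particular $\#(D^n\cap\kappa B)\asymp N^n$.

The polynomial $F(x):=w^df(x/w)$ is $H$-bounded, with leading form $G$. For a prime $\gotp$ of $D$, the values $F(wx)$ and $f(x)$ have the same $\gotp$-adic valuation.

\smallskip\noindent\emph{Primes with $M<\|\gotp\|\le N^{1/2}$.}
The locus $f=\nabla f=0$ has codimension at least $2$. So $f$ has $O(\|\gotp\|^{n-2})$ singular zeros and $O(\|\gotp\|^{n-1})$ non-singular zeros modulo $\gotp$. Lifting them, we find $O(\|\gotp\|^{2n-2})$ zeros modulo $\gotp^2$. The same bound holds for $F$, because $w$ is a unit at $\gotp$. By (C2), the primes in this range account for
$$\ll\sum_{\|\gotp\|>M}\frac{N^n}{\|\gotp\|^2}\ll\frac{N^n}M$$
points. We also see that $1-\mu_\gotp(U_\gotp)\ll\|\gotp\|^{-2}$.

\smallskip\noindent\emph{Primes with $\|\gotp\|>N^{1/2}$.}
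For $e\in\calv$, the polynomial $f(x+te)$ is irreducible in $K[x,t]$, and its leading coefficient in $t$ is the non-zero constant $G(e)$. So the points $x\in D^n$ at which it becomes reducible in $K[t]$ form a thin set \cite[\S3.3]{Se}. By \cite[\S3.6]{Se}, a thin set is a finite union of sets with the following property: there is a $\gamma<1$ such that, for infinitely many $\gotp$, the set meets at most $\gamma\|\gotp\|^n$ classes modulo $\gotp$. By the Chinese Remainder Theorem, each of these sets has density $0$.

The polynomial $F(wx+te)=w^df(x+(t/w)e)$ is irreducible exactly when $f(x+te)$ is. Hence Proposition \ref{p:large} shows that the primes in this range account for $o(N^n)$ points of $D^n\cap\kappa B$. This proves \eqref{e:tail}.

\smallskip\noindent\emph{Conclusion.}
We argue as in \cite{PS} and \cite[\S6.2]{DL}. The set defined by the conditions $x\in U_\gotp$ for $\|\gotp\|\le M$ has density $\prod_{\|\gotp\|\le M}\mu_\gotp(U_\gotp)$. Letting $M\to\infty$ and using \eqref{e:tail}, we obtain \eqref{e:conj}.

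Assume now that no $U_\gotp$ is empty. Replace finitely many $U_\gotp$ by non-empty compact open subsets. The same argument shows that the corresponding part of $X_{f,k}$ has density equal to the modified Euler product, which is positive. So $X_{f,k}$ meets every non-empty open subset of the closed set $\prod U_\gotp$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
In each case $\rk f\ge3$ for large $d$. It remains to check the inequality in Theorem \ref{t:crit}, and we may do so with any $E\ge E(d,k)$.

\smallskip\noindent{\bf (b)} Taking $u=0$ in \eqref{e:E}, we can use $E=\frac13d(d+1)d^{-2/(j+1)}$. As $d\to\infty$ we have $r\sim\sqrt{2/3}\,d^{j/(j+1)}$, and so
$$E\binom{r+j-2}{j-1}\sim\frac j2\left(\frac23\right)^{(j+1)/2}\frac{d^j}{j!}\,.$$
The factor $\frac j2(\frac23)^{(j+1)/2}$ is largest at $j=5$, where it equals $20/27$. Since $\binom{d+j-1}{j}\ge d^j/j!$, the inequality holds for large $d$.

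\smallskip\noindent{\bf (a)} Apply (b) with $j=\lfloor2/\varepsilon\rfloor$. We have $2/(j+1)<\varepsilon$ and $\binom{d+j-1}{j}\le d^j\le d^{2/\varepsilon}$.

\smallskip\noindent{\bf (c)} We have $E(d,k)\le E(d,2)$. Taking $u=\lfloor d/2\rfloor$, we can use $E=\frac38d^2+O(d)$, so that $r=\frac{\sqrt3}2d+O(1)$. Let $j=\lceil7\log d\rceil$. Then
$$\binom{d+j-1}{j}\Big/\binom{r+j-2}{j-1}=\frac{d+j-1}{j}\prod_{i=0}^{j-2}\frac{d+i}{r+i}\ge\frac dj\left(\frac{d+j}{r+j}\right)^{j-1}\gg\frac{d^{\,1+7\log(2/\sqrt3)}}{\log d}\,,$$
with an absolute constant. Since $7\log(2/\sqrt3)>1.006$, this exceeds $E$ for large $d$. Finally, $\binom{d+j-1}{j}\le(d+j)^j/j!\le d^{7\log d}$ for large $d$. \qed

\smallskip
Example \ref{eg:1000} is the case $j=2$, $u=5$. There $E=4995$, $r=100$ and $Er=499\,500<\binom{1001}{2}$.

\begin{rmk}
Theorem \ref{t:flat} also applies to exceptional sets of values with no arithmetic structure. Let $f\in\calo[x_1,\dots,x_n]$ have degree and rank as in Theorem \ref{t:main}(a), and let $W\subset\calo$ be any set of at most $N^{d^{1-\varepsilon}}$ elements. Then $f(x)\in W$ for only $o(N^n)$ points $x\in\calo(H)^n$. In particular, for large $H$, the polynomial $f$ takes more than $N^{d^{1-\varepsilon}}$ values on this box.

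To see this, repeat the proof of Proposition \ref{p:large} with $A=\{x\in\calo(H)^n\mid f(x)\in W\}$ and with $d+1$ in place of $d^3$. By interpolation, the restrictions to lines through rich points form a family of $O(N^E)$ polynomials, where $E=(d+1)d^{1-\varepsilon}$. This number is admissible by the proofs of (b) and (a).
\end{rmk}

\subsection{Some questions}
For $k=2$, Proposition \ref{p:pack} lowers the effective degree on a line only by a constant factor. This is why the subspaces must have dimension of order $\log d$.
\begin{itemize}
\item[({\bf A})] Is there an absolute constant $C$ such that \eqref{e:conj} holds for square-free values whenever $\rk f\ge d^C$?
\end{itemize}
For large $d$, a positive answer would follow from Theorem \ref{t:flat} if the exponent in Proposition \ref{p:pack} could be lowered to $d^{2-\delta}$ for some $\delta>0$, with $d^3$ replaced by any larger constant.

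The absence of an error term is due mainly to Lemma \ref{l:var}.
\begin{itemize}
\item[({\bf B})] Does Proposition \ref{p:large} hold with a saving of a power of $N$?
\end{itemize}
Such a saving would dispose of the large prime divisors also when the coordinates of $x$ are required to be prime.

\end{document}
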